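\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\newcommand{\finsub}{\subset\!\subset}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ol}{\overline}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}

\title{Comparison and almost finiteness in arbitrary dimension}
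\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every minimal topologically amenable action of a countable discrete group on a compact Hausdorff space has comparison. We also show that a free action of a countably infinite amenable group on a compact metrizable space is almost finite if and only if it has the small boundary property. In particular, minimal such actions have classifiable crossed products, as do all minimal amenable topologically free actions of nonamenable groups on compact metrizable spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let a countably infinite discrete group $\Gamma$ act on a compact metrizable space $X$. If the action is amenable, minimal and topologically free, then $C(X)\rtimes\Gamma$ is simple and nuclear and satisfies the UCT \cite{Tu99}. It is therefore classifiable exactly when it is $\cZ$-stable. The main dynamical criteria for this involve comparison. For amenable $\Gamma$ and free minimal actions, $\cZ$-stability follows from almost finiteness \cite{Ker20}, which is the conjunction of comparison and the small boundary property \cite{KS20}. For nonamenable $\Gamma$, comparison makes the crossed product purely infinite \cite{Ma19}. The following statement was conjectured for nonamenable groups in \cite[Conjecture D]{GGKN23} and posed as a question for free actions in \cite[Problem XXXIII]{STW25}.

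\begin{conjecture}\label{conj}
Minimal amenable actions of countable discrete groups on compact metrizable spaces have comparison.
\end{conjecture}

Most of the progress has required a restriction on the space. Following \cite{DZ23,KS20,KN21,Nar24a}, Naryshkin and Petrakos \cite{NP24} proved that free actions on finite-dimensional spaces are almost finite for a large class of amenable groups of dynamical origin. Since then it has been shown that
\begin{itemize}
\item all actions of amenable groups on zero-dimensional spaces have comparison, so that their free actions with the \emph{topological} small boundary property, and in particular those on finite-dimensional spaces, are almost finite (Glasner and Liu \cite{GL26});
\item Conjecture \ref{conj} holds on zero-dimensional spaces (Elek and Tim\'ar \cite{ET26} for free actions, and Liu, Ma and Wu \cite{LMW26} in general).
\end{itemize}
On general spaces the conjecture was known for special classes of groups, such as groups of polynomial growth \cite{Nar22}, the amenable groups treated in \cite{Nar24b}, and groups with paradoxical towers \cite{GGKN23}. It fails for nonamenable actions \cite{BP26}. Its analogue for amenable \'etale groupoids fails in infinite dimension, by an example of Keuppens and Martinez discussed in \cite[Section 1]{LMW26}.

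We prove the conjecture in full, and we determine which free actions of amenable groups are almost finite. The terminology is recalled in Section \ref{sec: prelim}.

\begin{theoremi}\label{thmA}
Every minimal amenable action of a countable discrete group on a compact Hausdorff space has comparison.
\end{theoremi}

\begin{theoremi}\label{thmB}
A free action of a countably infinite amenable group on a compact metrizable space is almost finite if and only if it has the small boundary property.
\end{theoremi}

Theorem \ref{thmB} contains the main theorem of \cite{NP24} and the almost finiteness theorem of \cite{GL26}, since the actions considered there have the small boundary property (see \cite[Section 7]{KS20}). We obtain classifiable crossed products from two classes of actions on compact metrizable spaces (Corollary \ref{cor: classif}):
\begin{itemize}
\item free minimal actions of infinite amenable groups with the small boundary property, as was expected in \cite[Section 9]{KS20};
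\item all minimal amenable topologically free actions of nonamenable groups, which answers \cite[Problem XXXII(2)]{STW25}.
\end{itemize}
Both theorems come from an estimate that needs neither minimality nor freeness.

\begin{theoremi}\label{thmC}
Let $\Gamma\act X$ be an amenable action of a countable discrete group on a compact Hausdorff space. Let $A\subset X$ be closed and let $B\subset X$ be open with $\Gamma B=X$. If $\mu(A)<\mu(B)$ for all invariant Radon probability measures $\mu$, then $A$ is subequivalent to $24$ copies of $B$.
\end{theoremi}

The key step in \cite{GL26} is the implication $3a\le 2b\Rightarrow a\le b$ in the clopen type semigroup. We take from that paper the strategy of repeatedly halving the number of copies of the target, although we do not use its results. In positive dimension each choice made in such a matching argument creates a boundary, and these boundaries can have large measure. We handle them by working in a factor generated by two functions supported in $B$, where any finite number of boundaries can be made to fit together into two copies of $B$ (Lemma \ref{lem: position}). We then halve the target at an additive cost that does not depend on the range of the matching (Lemma \ref{lem: halving}). Amenability of the action need not pass to the factor, so we record it in weights that are used only at the end (Definition \ref{def: system}).

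Section \ref{sec: prelim} contains the definitions and several preparatory lemmas. In Section \ref{sec: main} we carry out the halving argument and deduce the main results.

\section{Preliminaries}\label{sec: prelim}

Throughout, $\Gamma\act X$ is an action of a countable discrete group on a nonempty compact Hausdorff space. For $S\subset\Gamma$, let $M^S(X)$ be the set of Radon probability measures invariant under every element of $S$. We write $\finsub$ for finite subsets, $[n]=\{1,\dots,n\}$, and $(gf)(x)=f(g^{-1}x)$.

\subsection{Amenability, comparison, and almost finiteness}

\begin{definition}\label{def: amenable}
The action is \emph{amenable} if for all $K\finsub\Gamma$ and $\eps>0$ there are $F\finsub\Gamma$ and a continuous map $x\mapsto m_x$ from $X$ to the probability measures on $\Gamma$ supported in $F$ such that
\[
\sum_{\gamma\in\Gamma}|m_{gx}(g\gamma)-m_x(\gamma)|<\eps\qquad(g\in K,\ x\in X).
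\]
\end{definition}

See \cite[Section 4.3]{BO08}. Every action of an amenable group is amenable.

A \emph{multiset} in $X$ is a subset $A\subset X\times I$ with $I$ finite. Its \emph{sheets} are the sets $A\cap(X\times\{i\})$, which we often regard as subsets of $X$. We write $A+A'$ for the disjoint union and $nA$ for $A\times[n]$. We also put $1_A(x)=|\{i:(x,i)\in A\}|$ and $\mu(A)=\int 1_A\,d\mu$. A map $X\times I\to X\times J$ is \emph{elementary} if it has the form $(x,i)\mapsto(g_ix,j(i))$ with $g_i\in\Gamma$. Its restriction to a subset of one sheet is called a \emph{translation}.

\begin{definition}
Let $V$ be an open multiset. For a compact multiset $C$ we write $C\precsim V$ if there are an open multiset $E$ and elementary maps $s,t$ such that $C\subset s(E)$, $t(E)\subset V$, and $t$ is injective on $E$. We call $(E,s,t)$ a \emph{witness}. For an arbitrary multiset $A$, we write $A\precsim V$ if $C\precsim V$ for every compact $C\subset A$.
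\end{definition}

This is the usual dynamical subequivalence. It is transitive and compatible with sums \cite{Ma21}. We use the following consequences of compactness without further mention.
\begin{itemize}
\item If $C$ is compact and $C\precsim V$, then $U\precsim V_0$ for some open $U\supset C$ and some open $V_0$ with $\ol{V_0}\subset V$.
\item An elementary map that is injective on a compact set is injective on a neighbourhood of it.
\item If $s$ is elementary and $E$ is open, the points with at least $k$ preimages in $E$ form an open set. If this set contains a compact set $C$, then there is a compact $E_0\subset E\cap s^{-1}(C)$ in which every point of $C$ has at least $k$ preimages.
\item If $C$ is compact, $V$ is open and $\mu(C)<\mu(V)+c$ for all $\mu\in M^S(X)$, where $c\in\mathbb R$, then the same holds for some compact neighbourhood of $C$.
\end{itemize}

\begin{definition}
The action has \emph{comparison} if $A\precsim B$ whenever $A\subset X$ is closed, $B\subset X$ is open, $\Gamma B=X$, and $\mu(A)<\mu(B)$ for all $\mu\in M^\Gamma(X)$.
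\end{definition}

For minimal actions the condition $\Gamma B=X$ just says that $B\neq\emptyset$. For amenable groups it follows from the measure inequality, because every nonempty closed invariant set carries an invariant measure.

The action has the \emph{small boundary property} (SBP) if $X$ has a basis of open sets whose boundaries are null for all $\mu\in M^\Gamma(X)$. We need almost finiteness \cite{Ker20} only through the following result.

\begin{theorem}[{\cite[Theorems 3.13 and 6.1]{KS20}}]\label{thm: KS}
Suppose that $\Gamma$ is infinite and amenable, $X$ is metrizable, and the action is free.
\begin{enumerate}
\item The action is almost finite if and only if it has the SBP and comparison.
\item If the action has the SBP, then there are finitely many open sets $V_i$ and sets $S_i\finsub\Gamma$, as left invariant as we wish, such that the sets $sV_i$ $(s\in S_i)$ are pairwise disjoint and their union has measure at least $1/2$ for all $\mu\in M^\Gamma(X)$.
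\end{enumerate}
\end{theorem}

\subsection{Greedy matching and rounding}

The first lemma is a version of the greedy argument of \cite{Nar22}.

\begin{lemma}\label{lem: greedy}
Let $C$ be a compact multiset and $V$ an open multiset.
\begin{enumerate}
\item If $1_C\le 1_V$, then $C\precsim V$.
\item If $\mu(C)<\mu(V)$ for all $\mu\in M^\Gamma(X)$ and $\eta>0$, then there is an open multiset $U\precsim V$ with $\mu(C\setminus U)<\eta$ for all $\mu\in M^\Gamma(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the following step. Take a sheet $A$ of $C$, a sheet $D$ of $V$, an element $g\in\Gamma$ and an open set $A^+\supset A$. Record the open set $A^+\cap g^{-1}D$, to be moved by $g$ into $D$. Then replace $A$ by $A'=A\setminus g^{-1}D$ and $D$ by $D'=D\setminus g\ol{A^+}$. We have $gA'\cap D'=\emptyset$ and
\begin{equation}\label{eq: step}
1_{g^{-1}D'}-1_{A'}\ge 1_{g^{-1}D}-1_{\ol{A^+}}.
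\end{equation}
After any number of steps, the recorded sets have disjoint images in the original $V$ and cover everything removed from $C$.

For (i), perform one step with $g=e$ for each pair of sheets. Each time choose $A^+$ so small that $1_C\le 1_V$ remains true with $\ol{A^+}$ in place of $A$, which is possible by semicontinuity. By \eqref{eq: step} the inequality survives the step. At the end every sheet of $C$ is disjoint from every sheet of $V$, so nothing remains of $C$.

For (ii), fix $\delta>0$ with $\mu(C)+\delta<\mu(V)$ for all $\mu\in M^\Gamma(X)$. Perform a sequence of steps that includes every pair of sheets with every $g$. Choosing each $A^+$ small enough, we obtain from \eqref{eq: step} decreasing multisets $C_j,V_j$ with $\mu(C_j)+\delta<\mu(V_j)$ for all invariant $\mu$. Let $C_\infty$ and $V_\infty$ be the projections of $\bigcap C_j$ and $\bigcap V_j$ to $X$, so that $\Gamma C_\infty\cap V_\infty=\emptyset$. If $\mu(C_\infty)>0$ for an invariant $\mu$, then the normalized restriction $\mu'$ of $\mu$ to $\Gamma C_\infty$ is invariant and $\mu'(V_j)\to0$, a contradiction. The closed sets $\{\mu\in M^\Gamma(X):\mu(C_j)\ge\eta\}$ therefore decrease to the empty set, and one of them is empty. Let $U$ be the union of the sets recorded up to that step.
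\end{proof}

By (i), whether a compact multiset $C$ is subequivalent to $V$ depends only on $1_C$, and does so monotonically. We may thus write $f\precsim V$ for an upper semicontinuous function $f\colon X\to\Zb_{\ge0}$. For such functions $f,f_1,\dots,f_n$ and $g_1,\dots,g_n\in\Gamma$,
\begin{equation}\label{eq: move}
f\le\sum f_i\quad\text{and}\quad\sum g_if_i\precsim V\qquad\Longrightarrow\qquad f\precsim V.
\end{equation}

The next proof rounds the cumulative flow along each edge, a device from discrete load balancing \cite{ABS16}. What matters is that the bound does not depend on $M$.

\begin{lemma}\label{lem: rounding}
Let $S\finsub\Gamma$, let $C\subset X$ be closed, and let $M\in\Nb$. Suppose that $M\mu(C)<1$ for all $\mu$ in the (possibly empty) set $M^S(X)$. Then $MC\precsim(4|S|+3)X$.
\end{lemma}

\begin{proof}
Choose a continuous $f\ge M1_C$ with $\mu(f)<1$ for all $\mu\in M^S(X)$. The positive and negative parts of an $S$-invariant signed measure are $S$-invariant. Hence the Hahn--Banach theorem gives continuous real functions $\psi_s$ with
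\[
\Big\|f+\sum_{s\in S}(s\psi_s-\psi_s)\Big\|_\infty\le1 .
\]
Adding constants, assume that $0\le\psi_s\le T$ for some $T\in\Nb$. Fix an irrational $\theta\in(0,1)$, put $c=3|S|+2$, and let $u^s_j=\theta+j\psi_s/T$ for $0\le j\le T$. Define upper semicontinuous integer-valued functions
\begin{align*}
G_j&=\fl f+c+\sum_s\big(s\fl{u^s_j}+\fl{-u^s_j}\big), & z^s_j&=\fl{u^s_j}+\fl{-u^s_j}+1,\\
q_j&=\fl f+c+\sum_s\big(s\fl{u^s_j}+\fl{-u^s_{j+1}}\big), & p^s_j&=\fl{u^s_{j+1}}+\fl{-u^s_j}+1,
\end{align*}
where $j<T$ in the second line. Here $z_j^s$ is the indicator function of $\{u^s_j\in\Zb\}$, and $p_j^s\ge z_j^s$. Convexity gives $f+\sum_s(su^s_j-u^s_j)\ge-1$, and $u^s_{j+1}-u^s_j\le1$, so the choice of $c$ makes $G_j$ and $q_j$ nonnegative. Direct substitution gives
\[
q_j+\sum_sp^s_j=G_j+\sum_sz^s_{j+1}\ge G_j,\qquad q_j+\sum_ssp^s_j=G_{j+1}+\sum_ssz^s_j .
\]
If $u^s_j(x)$ and $u^s_{j'}(x)$ are integers, then so is $j'u^s_j(x)-ju^s_{j'}(x)=(j'-j)\theta$, and hence $j=j'$. Thus $\sum_jz^s_j\le1$ for each $s$, and
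\[
G_T+\sum_{j<T}\sum_ssz^s_j\le c+1+|S|=4|S|+3.
\]
Lemma \ref{lem: greedy}(i) and $T$ applications of \eqref{eq: move} give $G_0\precsim(4|S|+3)X$. Finally, $G_0=\fl f+c-|S|\ge M1_C$.
\end{proof}

\subsection{Factors generated by two functions}\label{ssec: factor}

Let $\varphi_1,\varphi_2\colon X\to[0,1]$ be continuous. Let $Y$ be the image of the map $\pi\colon x\mapsto(\varphi_1(gx),\varphi_2(gx))_{g\in\Gamma}$, with the action that makes $\pi$ equivariant. We view the $\varphi_l$ also as functions on $Y$ and put
\[
P=\{y\in Y:\varphi_1(y)+\varphi_2(y)>0\}.
\]
The following general position argument is in the spirit of \cite{Lin99}.

\begin{lemma}\label{lem: position}
The following hold for multisets in $Y$.
\begin{enumerate}
\item Given finitely many compact $K_\lambda$ and open $O_\lambda\supset K_\lambda$, there are open $U_\lambda$ with $K_\lambda\subset U_\lambda\subset\ol{U_\lambda}\subset O_\lambda$ and $\sum_\lambda\partial U_\lambda\precsim2P$.
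\item Given a finite open cover $\{O_\lambda\}$ of a compact multiset $H$, there are open $U_\lambda$ with pairwise disjoint closures $\ol{U_\lambda}\subset O_\lambda$ such that $U=\bigcup U_\lambda$ satisfies $H\setminus U\precsim2P$ and $\partial U\precsim2P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Call a subset of a sheet a box if it is defined by finitely many conditions $\varphi_l(gy)<\theta$ or $\varphi_l(gy)>\theta$ with $0<\theta<1$. Cover each $K_\lambda$ by finitely many boxes that remain inside $O_\lambda$ when the inequalities are made non-strict. By compactness we can enlarge these boxes slightly, keeping this property, so that all the conditions used have distinct thresholds $\theta$. Let $U_\lambda$ be the union of the boxes chosen for $K_\lambda$. Its boundary is covered by the sets $g^{-1}\{\varphi_l=\theta\}$ coming from its conditions. For each $l\in\{1,2\}$, the sets $\{\varphi_l=\theta\}$ that occur are pairwise disjoint compact subsets of $P$. This proves (i).

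(ii) By (i) there are open $V_\lambda\subset O_\lambda$ covering $H$ and an open $N\supset\bigcup\partial V_\lambda$ with $N\precsim2P$. Order the indices. The open sets $D_\lambda=V_\lambda\setminus\bigcup_{\kappa<\lambda}\ol{V_\kappa}$ are disjoint and cover $H\setminus N$, so each $(H\setminus N)\cap D_\lambda$ is compact. Apply (i) to the inclusions $(H\setminus N)\cap D_\lambda\subset D_\lambda$.
\end{proof}

For nonamenable groups we want such a factor to have no invariant measure. The first paragraph of the next proof is essentially a dual form of Moore's Ramsey characterization of amenability \cite{Moo13}.

\begin{lemma}\label{lem: no measure}
Suppose that $\Gamma$ is nonamenable and $\Gamma\act X$ is amenable. Let $B\subset X$ be open with $\Gamma B=X$. Then there are $\varphi_1,\varphi_2$ vanishing outside $B$ such that $\Gamma P=Y$ and $M^S(Y)=\emptyset$ for some $S\finsub\Gamma$.
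\end{lemma}

\begin{proof}
Let $0<\eps<1$. Take a minimal nonempty compact convex invariant set $\mathfrak M$ of means on $\Gamma$. It is not a single point, so there is a continuous affine surjection $\Phi\colon\mathfrak M\to[0,1]$. By minimality every orbit has closed convex hull $\mathfrak M$. By compactness there is therefore $K\finsub\Gamma$ such that the convex set $\{(\Phi(gz))_{g\in K}:z\in\mathfrak M\}$ misses the convex set $D=\{v\in\mathbb R^K:\max v-\min v\le1-\eps\}$. Take a nonzero linear functional whose infimum on the first set is at least its supremum on $D$. It vanishes on constants, so after scaling it is $a-b$ for disjointly supported probability vectors $a,b$. Its supremum on $D$ is then $1-\eps$. Consequently
\[
\sum_{g\in K}a(g)(1-\Phi(gz))\le\eps,\qquad\sum_{g\in K}b(g)\Phi(gz)\le\eps\qquad(z\in\mathfrak M).
\]

Choose a continuous $h\colon X\to[0,1]$ vanishing outside $B$ and $K_0\finsub\Gamma$ with $X=\bigcup_{g\in K_0}g^{-1}\{h=1\}$. Apply the above with $\eps<1/(4|K_0|)$, and let $m$ be as in Definition \ref{def: amenable} for $K$ and $\eps$. Fix $z_0\in\mathfrak M$ and put $z(x)=\sum_\gamma m_x(\gamma)\gamma z_0$ and $f(x)=\Phi(z(x))$. Then $|f(gx)-\Phi(gz(x))|\le\eps$ for $g\in K$. The functions $\varphi_1=h(1-f)$ and $\varphi_2=hf$ thus satisfy
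\[
\sum_{g\in K} a(g)\varphi_1(gy)\le2\eps,\qquad\sum_{g\in K} b(g)\varphi_2(gy)\le2\eps,\qquad\sum_{g\in K_0}(\varphi_1+\varphi_2)(gy)\ge1
\]
for all $y\in Y$. The last inequality gives $\Gamma P=Y$. Integrating all three against a measure invariant under $S=K\cup K_0$ would give $1\le4\eps|K_0|$, which is false.
\end{proof}

\subsection{Orienting short cycles}

Our graphs may have loops and parallel edges, which count as cycles of length $1$ and $2$. Each edge consists of two half-edges. Given a finite set $\Lambda$, a \emph{$\Lambda$-graph} is a graph with a direction on each edge, in which the half-edges at each vertex have distinct labels from $\Lambda$. Cycles and distances ignore the directions. The next lemma uses augmenting paths, as in \cite{DZ23,GL26}.

\begin{lemma}\label{lem: cycles}
Fix $\Lambda$ and $L\in\Nb$, and call a cycle short if its length is at most $L$. There are $r\in\Nb$ and a rule for redirecting the edges that lie on short cycles of a $\Lambda$-graph such that
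\begin{enumerate}
\item every vertex on a short cycle has an outgoing edge that lies on a short cycle;
\item the new directions at a vertex depend only on the isomorphism type of the $\Lambda$-graph in the ball of radius $r$ around it.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to the union of the short cycles, and call a vertex of out-degree $0$ a sink. Call a directed path of length at most $L$ \emph{reversible} if it starts at a vertex of out-degree at least $2$, passes through vertices of out-degree $1$, and ends at a sink. Every sink $v$ is the end of such a path. Indeed, walk from $v$ around a short cycle. As long as the vertices met have out-degree $1$, we walk against the direction of the edges, and this cannot continue until we return to $v$.

The type of a path is the sequence of labels of its half-edges. Two reversible paths that meet have the same start or the same end. If they also have the same type, they coincide. We may therefore reverse all reversible paths of one type simultaneously. This removes the sinks at their ends and creates no new sinks. A \emph{round} consists of doing so for each of the finitely many types, in a fixed order.

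Suppose that a sink $v$ survives a round. A path to $v$ that was reversible at the start of the round must then have been met by a reversed path, so some sink within distance $2L$ of $v$ was removed. Hence no sink survives $(|\Lambda|+1)^{2L}$ rounds. The number of steps is bounded, and each depends only on a bounded neighbourhood, which gives (ii).
\end{proof}

\section{Comparison from halving and the main results}\label{sec: main}

Through Proposition \ref{prop: main}, the action $\Gamma\act X$ is amenable and $\pi\colon X\to Y$ and $P$ are as in Subsection \ref{ssec: factor}. Multisets are taken in $Y$, and $\widehat A$ denotes the preimage of $A$ in $X$. We write $A\precsim_YV$ for subequivalence in $Y$, and $A\precsim_XV$ for $\widehat A\precsim\widehat V$. Elementary maps lift to $X$, and each fibre of the lift projects bijectively onto a fibre of the original map. In particular, $\precsim_Y$ implies $\precsim_X$.

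\begin{definition}\label{def: system}
Let $A,V$ be open multisets, $k\in\Nb$ and $0<\eps<1/3$. A \emph{$(k,\eps)$-system from $A$ to $V$} consists of an open multiset $E$ of \emph{arrows}, elementary \emph{source} and \emph{target} maps $s,t$ with $s(E)\subset A$ and $t(E)\subset V$, and a continuous \emph{weight} $w\colon\widehat E\to[0,1]$, such that
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item every point of $A$ is the source of at least $k$ arrows;
\item the arrows in $\widehat E$ with any given source have total weight at most $1$;
\item distinct $e,e'\in\widehat E$ with the same target satisfy $w(e)+w(e')\ge1-\eps$.
\end{enumerate}
\end{definition}

Note that the arrows live in $Y$, whereas the weight may depend on the point of $X$. Disjoint unions of systems are systems. For an open $E'\subset E$, let $A(E',l)$ be the open set of points that are the source of at least $l$ arrows in $E'$. Restriction gives an $(l,\eps)$-system from $A(E',l)$ to $t(E')$.

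\begin{lemma}\label{lem: realize}
Consider a $(k,\eps)$-system from $A$ to $V$.
\begin{enumerate}
\item If $k\ge3$, then $(k-2)A\precsim_XV$.
\item Let $U\subset A$ be open, and let $O$ be the set of points that are the target of two distinct arrows with sources in $U$. Then $O$ is open and $O\precsim_X2U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $e\in\widehat E$ light if $w(e)<(1-\eps)/2$, and heavy otherwise. The light arrows form an open set, on which $t$ is injective by (S3). By (S2), each point is the source of at most two heavy arrows. Hence each point of $\widehat A$ is the source of at least $k-2$ light arrows, and (i) follows from Lemma \ref{lem: greedy}(i).

In (ii), openness is clear. Given a compact $C\subset\widehat O$, choose a compact set of arrows with sources in $\widehat U$ in which each point of $C$ is a target at least twice. Its heavy arrows form a compact set $H$ with $t(H)\supset C$. Since $s$ is at most two-to-one on $H$, Lemma \ref{lem: greedy}(i) gives $H\precsim2\widehat U$. Thus $C\precsim2\widehat U$.
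\end{proof}

We now prove our substitute for the three-to-two theorem of \cite{GL26}. The two copies of a target point are viewed as the two halves of an edge. Orienting edges by means of nearby short cycles is familiar from distributed algorithms \cite{GS17}. Using amenability to select a direction in a tree goes back to \cite{Ada90}.

\begin{lemma}\label{lem: halving}
Let $C$ be compact and $V$ open with $k^2C\precsim_Y2V$, and let $0<\eps<1/3$. Then there are an open multiset $A$ with $C\precsim_YA$ and a $(k,\eps)$-system from $A$ to $V+6P$.
\end{lemma}

\begin{proof}
\emph{Step 1: the graphs.} Say $C\subset Y\times I_0$. Put $I=I_0\times[k]$, $Q=C\times[k]\subset Y\times I$ and $H=Q\times[k]=k^2C$. We call $v\in Y\times I$ a vertex and $(v,j)$, for $j\in[k]$, a half-edge at $v$.

Apply Lemma \ref{lem: position}(ii) to the cover of $H$ given by a witness. We get open sets $U_\lambda$ $(\lambda\in\Lambda)$ of half-edges, each within one sheet and with pairwise disjoint closures, whose union $U$ satisfies $H\setminus U\precsim_Y2P$ and $\partial U\precsim_Y2P$. We also get an injection $\sigma\colon\ol U\to V\times[2]$ that is a translation by some $g_\lambda$ on each $\ol{U_\lambda}$. Let $\iota$ exchange the two copies of $V$, and put
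\[
\Delta=\{h\in\ol U:\iota\sigma(h)\in\sigma(\partial U)\}.
\]
The injection $\sigma^{-1}\iota\sigma\colon\Delta\to\partial U$ is a translation on each of finitely many disjoint compact pieces, so $\Delta\precsim_Y2P$. Let $\Sigma$ be the closed set of vertices that have a half-edge outside $U\setminus\Delta$. Then $\Sigma\cap Q\precsim_Y4P$. Fix a witness for this, and let $\Omega\supset\Sigma\cap Q$ be the open set that it covers.

For $y\in Y$ we define a $\Lambda$-graph $\cG_y$ on $\Gamma\times I$. The vertex $(g,i)$ represents $(gy,i)$. It has a half-edge $(g,i,j)$ with label $\lambda$ whenever $(gy,i,j)\in U_\lambda$. Half-edges $(g,i,j)$ and $(g',i',j')$ with labels $\lambda$ and $\kappa$ are \emph{partners} if
\[
\iota\sigma(gy,i,j)=\sigma(g'y,i',j')\quad\text{and}\quad g_\lambda g=g_\kappa g'.
\]
A half-edge has at most one partner, and it has one exactly when $\iota\sigma(gy,i,j)\in\sigma(U)$. The edges of $\cG_y$ are the pairs of partners, directed from the first copy of $V$ to the second.

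Right multiplication by $g^{-1}$ identifies $\cG_y$ with $\cG_{gy}$. All constructions below respect these identifications, so they descend to the vertices and half-edges represented. For $h\in U\setminus\Delta$, the point $\iota\sigma(h)$ lies either in the open set $\sigma(U)$ or outside the compact set $\sigma(\ol U)$. Therefore:
\begin{itemize}
\item[$(*)$] If a vertex of $\cG_y$ represents a point outside $\Sigma$, then its half-edges, their partners and all their labels are the same in $\cG_{y'}$ for $y'$ near $y$.
\end{itemize}

\emph{Step 2: the weights.} Take $F$ and $m$ as in Definition \ref{def: amenable} for $\{g_\kappa^{-1}g_\lambda:\kappa,\lambda\in\Lambda\}$ and $\eps/2$. Fix a linear order on $F\times I$ and an integer $T\ge4|F||I|/\eps$.

Let $x\in X$, and let $v=(g,i)$ be a vertex of $\cG_{\pi(x)}$, whose graph distance we denote by $d$. For $\gamma\in g^{-1}F$ and $l\ge0$, consider the vertices $(g',i')$ within distance $l$ of $v$ that satisfy $g'\gamma\in F$. Let $\nu(v,\gamma,l)$ be the one for which $(g'\gamma,i')$ is least. Let $q_v$ be the distribution of $\nu(v,\gamma,l)$ when $\gamma$ is chosen with probability $m_{gx}(g\gamma)$ and $l$ is chosen uniformly from $[T]$.

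If $v'$ is adjacent to $v$, the two distributions of $\gamma$ are within $\eps/2$ in $\ell^1$. For $\gamma$ in both supports, $\nu(v',\gamma,l)=\nu(v,\gamma,l)$ whenever $\nu(v,\gamma,l-1)=\nu(v,\gamma,l+1)$. This is because the $l$-ball around $v'$ lies between the $(l-1)$-ball and the $(l+1)$-ball around $v$. By monotonicity in $l$, there are at most $2|F||I|$ exceptional values of $l$. Hence
\begin{equation}\label{eq: q}
|q_v(D)-q_{v'}(D)|\le\eps\quad\text{for every set $D$ of vertices.}
\end{equation}

For a half-edge $h$ at $v$ whose partner $h'$ is at $v'$, put
\[
w(h)=q_v\{u:d(u,v')<d(u,v)\}.
\]
Put $w(h)=0$ if $h$ has no partner. Let $L=2T+1$, and let $W\subset Y\times I$ be the set of vertices lying on cycles of length at most $L$. Suppose that $v\notin W$ and $d(u,v)\le T$. Then at most one half-edge at $v$ leads closer to $u$, and no neighbour of $v$ is at the same distance from $u$ as $v$ is. Otherwise $v$ would lie on a cycle of length at most $L$. Together with \eqref{eq: q}, this gives
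\begin{equation}\label{eq: w}
\sum_{h\text{ at }v}w(h)\le1\quad\text{and}\quad w(h)+w(h')\ge1-\eps\qquad(v\notin W).
\end{equation}

\emph{Step 3: a potential.} Redirect the edges on cycles of length at most $L$ by Lemma \ref{lem: cycles}. With $r$ as in that lemma, put $\rho=\max\{r,L\}+2$. Choose a continuous $\chi\colon Y\times I\to[0,\rho]$ that vanishes on a neighbourhood of $\Sigma$ and equals $\rho$ on $Q\setminus\Omega$. Define
\[
\delta(v)=\min_u\big(\chi(u)+d(v,u)\big)\in[0,\rho].
\]

We claim that $\delta$ is continuous on $Y\times I$. Fix $y$ and a vertex $v$ of $\cG_y$. Consider the finitely many paths from $v$ of length at most $\rho$ whose vertices, except possibly the last, represent points outside $\Sigma$. By $(*)$ they persist in $\cG_{y'}$ for $y'$ near $y$. Again by $(*)$, any other path of length at most $\rho$ from $v$ in $\cG_{y'}$ extends one of them that ends in $\Sigma$ for $y$. At that endpoint $\chi$ vanishes also for $y'$, so the extension does not affect the minimum. Thus $\delta$ is locally a minimum of finitely many continuous functions.

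The open set $G=\{\delta>\rho-\frac12\}$ consists of vertices at distance at least $\rho$ from $\Sigma$. By $(*)$, the ball of radius $\rho-1$ around a vertex is locally constant on $G$. It follows that $W\cap G$ is clopen in $G$, that the new directions are locally constant on $G$, and that $w$ is continuous on the half-edges at $\widehat G$. The set $\{\delta=\rho\}\setminus W$ is therefore compact, and Lemma \ref{lem: position}(i) gives an open $A_1$ with
\[
\{\delta=\rho\}\setminus W\subset A_1\subset\ol{A_1}\subset G\setminus W,\qquad\partial A_1\precsim_Y2P .
\]

Let $h$ be a half-edge at a vertex $v\notin\Sigma\cup\ol{A_1}$, with partner $h'$ at $v'$. Call $h$ \emph{claimed} if at least one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\delta(v')<\delta(v)-\frac12$;
\item $v\in G$, the edge lies on a cycle of length at most $L$, and its new direction is from $h$ to $h'$.
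\end{enumerate}
The claimed half-edges form an open set.

Every $v\in Q\setminus(\Omega\cup\ol{A_1})$ has a claimed half-edge. Indeed, $\chi(v)=\rho$. If $\delta(v)<\rho$, the first step of a minimizing path lowers $\delta$ by $1$, and (a) applies. If $\delta(v)=\rho$, then $v\in W$, and (b) applies to some half-edge by Lemma \ref{lem: cycles}.

Moreover, if $h$ is claimed, then $h'$ is not claimed and $v'\notin A_1$. In case (a) this holds because $v'\notin G$ and (a) cannot hold in both directions. In case (b) we have $v'\in W$, condition (b) fails for $h'$ because of the direction, and (a) fails for $h'$ because $\delta(v)>\rho-\frac12\ge\delta(v')-\frac12$.

\emph{Step 4: the system.} We use three kinds of arrows, splitting sets of half-edges according to their labels so that the maps are elementary.
\begin{itemize}
\item The claimed half-edges $h$, with weight $0$. The source is the underlying point of $Y\times I_0$, and the target is the $V$-coordinate of $\sigma(h)$.
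\item The points of the witnesses for $\Sigma\cap Q\precsim_Y4P$ and $\partial A_1\precsim_Y2P$, with weight $0$. Their sources are projected to $Y\times I_0$, and their targets lie in $4P+2P$.
\item All half-edges $h$ at vertices $v\in A_1$, with weight $w(h)$. The source is $v$ itself, and the target is the $V$-coordinate of $\sigma(h)$.
\end{itemize}
Let $A_0\subset Y\times I_0$ be the open set of points that are the source of at least $k$ arrows of the first two kinds. Discard the arrows of these kinds with other sources, and put $A=A_0+A_1$.

Condition (S1) is clear. By Step 3, distinct arrows with the same target are partners of the third kind. So (S2) and (S3) follow from \eqref{eq: w}. Finally, let $c\in C$. Either one of the $k$ vertices $(c,j)\in Q$ lies in $A_1$, or each of them supplies an arrow of the first two kinds, in which case $c\in A_0$. Hence $C\precsim_YA$.
\end{proof}

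To halve again, we must return to arrows with distinct targets. The next lemma shows that all shared targets can be collected in five copies of $P$. The price is a multiplicity that does not depend on $k$.

\begin{lemma}\label{lem: merging}
Let $0<\eps<1/3$. Consider a $(3kn,\eps/2)$-system from $A$ to $nP$, and let $C\subset A$ be compact. Then there are open multisets $A',A''$ such that $kA'\precsim_YnP$, there is a $(k,\eps)$-system from $A''$ to $5P$, and
\[
C\precsim_X3^n(A'+A'').
\]
\end{lemma}

\begin{proof}
The open sets $A_i$ of points with at least $3k$ arrows into $P\times\{i\}$ cover $A$. We replace $A$ by $A_1+\dots+A_n$, keeping at $A_i$ only the arrows into $P\times\{i\}$. By Lemma \ref{lem: position}(i) there is an open $U=U_1+\dots+U_n$ with $\ol{U_i}\subset A_i$, $C\precsim_YU$ and $\partial U\precsim_Y2P$. Fix a witness for the last relation, and let $N\supset\partial U$ be the open set that it covers. Choose a compact $E_0\subset E\cap s^{-1}(\ol U)$ in which every point of $\ol U$ has at least $3k$ arrows.

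Let $E_N$ be the open set of arrows $e$ for which some arrow $e'\ne e$ has $t(e')=t(e)$ and $s(e')\in N$. Let $O_i\subset P$ be the set of $y$ such that $(y,i)$ is the target of two distinct arrows with sources in $U_i$. By Lemma \ref{lem: realize}(ii), it is open and
\begin{equation}\label{eq: O}
O_i\precsim_X2U_i .
\end{equation}

If two distinct arrows of the compact set $E_0\setminus E_N$ have the same target $(y,i)$, then their sources lie in $\ol U\setminus N\subset U$, so $y\in O_i$. These points $y$ form a compact set. Let $W_i$ be an open neighbourhood of it with $\ol{W_i}\subset O_i$. The compact sets $\ol{W_i}\setminus\bigcup_{j<i}O_j$ are pairwise disjoint, so they have pairwise disjoint open neighbourhoods $D_i\subset P$. Define open sets of arrows as follows.
\begin{itemize}
\item The arrows of $E_0\setminus E_N$ with target outside $\bigcup_iW_i\times\{i\}$ form a compact set on which $t$ is injective. Let $E_1\subset E$ be an open neighbourhood of it on which $t$ is still injective.
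\item Let $E_2$ consist of the arrows with target in $\bigcup_iD_i\times\{i\}$.
\item Let $E_3$ consist of the arrows with target in $\bigcup_{j<i}O_j\times\{i\}$.
\end{itemize}
Then $H=E_0\setminus(E_1\cup E_2\cup E_3)$ is a compact subset of $E_N$.

We give the arrows near $H$ new targets. Near any point of $H$ there is a translation $e\mapsto e'$ with $e'$ as in the definition of $E_N$. On a smaller neighbourhood we can follow it by $s$ and then by a translation from the witness covering $N$. The result is a translation into $2P$. Since the target map of a witness is injective, the image of $e$ determines $s(e')$, whichever local choices were made. This is true in $X$ as well as in $Y$.

By Lemma \ref{lem: position}(ii), there are finitely many pairwise disjoint open sets of arrows, each carrying such a translation, that cover $H$ up to a compact remainder subequivalent to $2P$. On these sets we keep the sources and weights, and use the translations as the new target map. For the remainder we take a witness, covering an open subset of $E$, with values in two further copies of $P$. Each of its points becomes a new arrow of weight $0$, with the source of the old arrow that it covers. In this way every arrow in an open set $E_4\supset H$ gives at least one new arrow into $4P$, and at most one of nonzero weight. So (S2) holds for the new arrows.

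To check (S3), take distinct new arrows in $X$ with the same target. They come from distinct old arrows $e_1,e_2$ with $s(e_1')=s(e_2')$. If $t(e_1)=t(e_2)$, the old condition (S3) applies. Otherwise $e_1'\ne e_2'$, so $w(e_1')+w(e_2')\le1$, and
\[
w(e_1)+w(e_2)\ge2(1-\eps/2)-w(e_1')-w(e_2')\ge1-\eps .
\]
Restricting the new arrows, we obtain a $(k,\eps)$-system from $A(E_4,k)$ to $4P$. As the $D_i$ are disjoint, forgetting the index $i$ gives a $(k,\eps)$-system from $A(E_2,k)$ to $P$. Put
\[
A'=A(E_1,k),\qquad A''=A(E_2,k)+A(E_4,k).
\]
Then $kA'\precsim_YE_1\precsim_YnP$ by Lemma \ref{lem: greedy}(i).

A point of $U_i$ has at least $3k$ arrows in $E_1\cup\dots\cup E_4$. So it lies in $A(E_l,k)$ for some $l\in\{1,2,4\}$, or else in $A(E_3,3)\cap A_i$. By Lemma \ref{lem: realize}(i), we have $A(E_3,3)\cap A_i\precsim_X\bigcup_{j<i}O_j$. Using \eqref{eq: O}, we get
\[
U_1+\dots+U_i\precsim_XA'+A''+3(U_1+\dots+U_{i-1}).
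\]
Induction on $i$ gives $U\precsim_X3^n(A'+A'')$.
\end{proof}

\begin{proposition}\label{prop: main}
For every $n\in\Nb$ there is $M(n)\in\Nb$, depending only on $n$, such that every compact multiset $C$ with $M(n)C\precsim_YnP$ satisfies $C\precsim_X23P$.
\end{proposition}

\begin{proof}
We prove the following claim by induction on $n$. For every $N\in\Nb$ there are $k$ and $\eps$, depending only on $n$ and $N$, such that $NA\precsim_X23P$ whenever there is a $(k,\eps)$-system from $A$ to $nP$. For $n\le23$, Lemma \ref{lem: realize}(i) allows $k=N+2$ and $\eps=1/4$.

For $n\ge24$, put $n'=\lceil n/2\rceil+11<n$, and let $(k,\eps)$ be the pair given by the claim for $n'$ and $3^nN$. We show that $(3k^2n,\eps/2)$ works for $n$ and $N$. Take such a system from $A$ to $nP$ and a compact $C\subset A$. Lemma \ref{lem: merging} gives $A'$ with $k^2A'\precsim_YnP$ and a $(k^2,\eps)$-system from $A''$ to $5P$ such that $C\precsim_X3^n(A'+A'')$. In this relation $A'$ can be replaced by the interior of a compact set $C'\subset A'$. Lemma \ref{lem: halving}, with $V=\lceil n/2\rceil P$, gives $A'''$ with $C'\precsim_YA'''$ and a $(k,\eps)$-system from $A'''$ to $(\lceil n/2\rceil+6)P$. So there is a $(k,\eps)$-system from $A''+A'''$ to $n'P$, and
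\[
NC\precsim_X3^nN(A''+A''')\precsim_X23P .
\]
This proves the claim.

Now let $(k,\eps)$ be the pair for $n$ and $N=1$, and put $M(n)=k$. A witness for $kC\precsim_YnP$, given weight $0$, restricts to a $(k,\eps)$-system from a neighbourhood of $C$ to $nP$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose first that $\Gamma$ is nonamenable. Take $Y$ and $S$ from Lemma \ref{lem: no measure}, so that $\widehat P\subset B$ and $Y\precsim_YlP$ for some $l$. Put $n=(4|S|+3)l$. Lemma \ref{lem: rounding}, applied in $Y$, gives $M(n)Y\precsim_YnP$. By Proposition \ref{prop: main},
\begin{equation}\label{eq: nonamenable}
X\precsim23B .
\end{equation}

Now let $\Gamma$ be amenable. Choose a continuous $\varphi_1\colon X\to[0,1]$ vanishing outside $B$ and $K\finsub\Gamma$ with $X=\bigcup_{g\in K}g^{-1}\{\varphi_1=1\}$. The compact sets $\{\mu\in M^S(X):\mu(A)\ge\mu(B)\}$, for $S\finsub\Gamma$, have empty intersection. So there is a finite $S\supset K$ with $\mu(A)<\mu(B)$ for all $\mu\in M^S(X)$. Put
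\[
n=(4|S|+3)|K|,\qquad\eta=\frac1{M(n)|K|^2}.
\]
Lemma \ref{lem: greedy}(ii), applied to the subgroup $\langle S\rangle$, gives an open $U\precsim B$ such that $R=A\setminus U$ has $\mu(R)<\eta$ for all $\mu\in M^S(X)$. The compact set $R'=KR\cap\{\varphi_1=1\}$ then has an open neighbourhood in $B$ whose measure is less than $|K|\eta$ for all $\mu\in M^S(X)$. Choose a continuous $\varphi_2\colon X\to[0,1]$ that equals $1$ on $R'$ and vanishes outside this neighbourhood.

Let $Y$ be the factor generated by $\varphi_1$ and $\varphi_2$. Then $\widehat P\subset B$ and $Y\precsim_Y|K|P$. Put $C=\{\varphi_2\ge1/2\}\subset Y$. Since $\langle S\rangle$ is amenable, every $\mu\in M^S(Y)$ lifts to $M^S(X)$, and so $M(n)|K|\mu(C)<1$. Lemma \ref{lem: rounding} gives $M(n)|K|C\precsim_YnP$, and Proposition \ref{prop: main} gives $|K|C\precsim_X23P$. The open sets $g^{-1}\{\varphi_2>1/2\}$, for $g\in K$, cover $R$. Hence $R\precsim23B$, and $A\subset U\cup R$ gives $A\precsim24B$.
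\end{proof}

For amenable groups, the constant can be removed when there are small open sets that meet every orbit.

\begin{theorem}\label{thm: small}
Let $\Gamma$ be amenable. Suppose that for every $\eta>0$ there is an open $Z\subset X$ with $\Gamma Z=X$ and $\mu(Z)<\eta$ for all $\mu\in M^\Gamma(X)$. Then $\Gamma\act X$ has comparison.
\end{theorem}

\begin{proof}
Let $A$ be closed and $B$ open with $\mu(A)<\mu(B)$, where $\mu$ ranges over $M^\Gamma(X)$ throughout. The gap is bounded below, by compactness. Shrinking a set given by the hypothesis, we find an open $Z$ with $\Gamma Z=X$ and $\mu(A)+24\mu(\ol Z)<\mu(B)$. Finitely many translates of $Z$ cover $X$, so $\mu(Z)\ge c$ for some constant $c>0$.

Apply Lemma \ref{lem: greedy}(ii) to $A+24\ol Z$ and $B$. It gives an open $U=U_0+U_1+\dots+U_{24}\precsim B$ such that the closed set
\[
R=(A\setminus U_0)\cup\bigcup_{i=1}^{24}(\ol Z\setminus U_i)
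\]
has $\mu(R)<c/2$. Then $\mu(R)<\mu(Z\setminus R)$, and Theorem \ref{thmC} gives
\[
R\precsim24(Z\setminus R)\precsim U_1+\dots+U_{24}.
\]
As $A\subset U_0\cup R$, we conclude that $A\precsim U\precsim B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $X$ is finite, the action is transitive and the statement is immediate. So assume that $X$ is infinite. Then it has no isolated points and all orbits are infinite.

If $\Gamma$ is amenable, a given point is null for all invariant measures, so it has neighbourhoods of uniformly small measure. By minimality, Theorem \ref{thm: small} applies.

If $\Gamma$ is nonamenable, let $B$ be a nonempty open set and let $x\in X$. The orbit of $x$ has at least $23$ points in $B$, so $23B'\precsim B$ for a small neighbourhood $B'$ of $x$. By \eqref{eq: nonamenable}, $X\precsim23B'\precsim B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
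By Theorem \ref{thm: KS}(i), it suffices to show that the SBP implies comparison. Let $\eta>0$. Since $\Gamma$ is infinite, we can take the sets in Theorem \ref{thm: KS}(ii) with $|S_i|>1/\eta$ for all $i$. Then $Z=\bigcup_iV_i$ satisfies $0<\mu(Z)<\eta$ for all $\mu\in M^\Gamma(X)$. In particular $\Gamma Z=X$, and Theorem \ref{thm: small} applies.
\end{proof}

\begin{corollary}\label{cor: classif}
Let $\Gamma\act X$ be a minimal action of a countably infinite group on a compact metrizable space.
\begin{enumerate}
\item If $\Gamma$ is amenable and the action is free and has the SBP, then $C(X)\rtimes\Gamma$ is $\cZ$-stable, and hence classifiable.
\item If $\Gamma$ is nonamenable and the action is amenable and topologically free, then $C(X)\rtimes\Gamma$ is a Kirchberg algebra satisfying the UCT.
\end{enumerate}
\end{corollary}

\begin{proof}
Free minimal almost finite actions have $\cZ$-stable crossed products \cite[Theorem 12.4]{Ker20}, so (i) follows from Theorem \ref{thmB}. In (ii) there is no invariant measure, by Lemma \ref{lem: no measure}. A minimal topologically free action with comparison and no invariant measure has a simple purely infinite reduced crossed product \cite[Theorem 1.1]{Ma19}, and comparison holds by Theorem \ref{thmA}. Amenability of the action gives nuclearity \cite{BO08} and the UCT \cite{Tu99}.
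\end{proof}

\begin{remark}
We do not know whether $24$ can be replaced by $1$ in Theorem \ref{thmC} for arbitrary non-minimal actions. For amenable groups, Theorem \ref{thm: small} shows that it can for free actions with the SBP and for all extensions of infinite minimal systems.
\end{remark}

\end{document}
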